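\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ii}{\mathrm i}
\newcommand{\be}{\mathbf e}

\begin{document}

\title{Smooth response characterizes uniform hyperbolicity}
\author{Claude}
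\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove converses to the theorem that hyperbolic attractors respond smoothly to perturbations. A robustly transitive attractor is uniformly hyperbolic if and only if, along every nearby family of diffeomorphisms, all parameter derivatives of the iterates of a smooth measure stay bounded in time. For time-dependent perturbations no assumption on the dynamics is needed. An invariant measure has the corresponding property if and only if it is a finite convex combination of SRB measures of hyperbolic attractors, and the volume has it if and only if the diffeomorphism is structurally stable. We also show that derivatives of high order grow exponentially for generic families with a persistent tangency, and we characterize uniform expansion among transitive non-uniformly expanding maps by the regularity of their transfer operators. The results hold in every dimension.
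\end{abstract}

\subjclass[2020]{37C20, 37C30, 37C40, 37D20, 37D25}
\keywords{Linear response, SRB measure, structural stability, transfer operator, non-uniform hyperbolicity}

\maketitle

\section{Introduction}

The statistics of a uniformly hyperbolic system depend smoothly on the system. Katok, Knieper, Pollicott and Weiss \cite{KKPW89} proved this for the entropy of Anosov flows, and Ruelle \cite{Ru97} for the SRB measure of a hyperbolic attractor. The spectral method of Gou\"ezel and Liverani \cite{GL06} gives derivatives of every order. It controls the approach to equilibrium as well as the equilibrium itself. Time-dependent perturbations appear already in \cite{Ru97}, and have been studied more recently in \cite{DS,CN,GaLu}.

Much effort has gone into removing the hyperbolicity. Dolgopyat \cite{Do04} obtained linear response at rapidly mixing partially hyperbolic maps with isometric center. Bomfim, Castro and Varandas \cite{BCV16} differentiated the pressure, the maximal entropy measure and its correlation function on open sets of non-uniformly expanding maps, by bounding the first derivatives of finite time approximations. For each finite $k$, Zhang \cite{Zh18} found open sets of partially hyperbolic endomorphisms with $C^k$ response. Ruelle \cite{Ru18} conjectures that the first order formula survives tangencies when the stable dimension is large. Failures of differentiability are known for interval maps \cite{BS08,BBS15} and for certain skew products \cite{Zh18}. The study of such failures in higher dimension was proposed in \cite{Ba14}.

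This leaves a basic question: is hyperbolicity only a tool in response theory, or is it forced by the conclusion? We answer it for response of all orders, uniform in time. In that form the conclusion is equivalent to hyperbolicity. For autonomous perturbations we prove this for robustly transitive attractors. For time-dependent perturbations we prove it for every smooth diffeomorphism and every invariant measure.

The closest precedents that we know are topological. Axiom A with strong transversality is equivalent to time-dependent stability (Franks \cite{Fr74}), to infinitesimal and to structural stability (Ma\~n\'e \cite{Ma77,Ma87}), and to Lipschitz shadowing (Pilyugin and Tikhomirov \cite{PT10}). From this circle of ideas we take the use of bounded orbits in the cotangent bundle as the obstruction to hyperbolicity. Those hypotheses control every orbit. Ours control only averages, in which the contribution of a bad orbit is exponentially small and may be cancelled by other orbits.

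The mechanism of our proof is as follows. Suppose that a covector first grows and then shrinks under iteration. A ripple on a density is then compressed to a tiny wavelength, and later stretched until it is visible again. At the moment of greatest compression a tiny change of the parameter reverses its sign, so high derivatives are large. Two arguments rule out cancellation. First, we steer the ripple by small perturbations, each chosen in view of the current density, and lose only a bounded factor at each step. Second, along a slowly recurrent orbit, an inclusion--exclusion identity recovers the effect of these time-dependent perturbations exactly from autonomous ones. In the opposite direction, from hyperbolicity to smoothness, we use the known techniques of \cite{KL99,GL06,BT07,FRS08}. Anisotropic spaces for flows with strong transversality were built in \cite{DR19,Me}.

Two limits of the results should be stated. They concern derivatives of high order, so they do not decide first order response. Also, in the autonomous case we use either the transients or a stationary state with resetting. We do not prove that smoothness of the limiting SRB measure alone, under autonomous perturbations, implies hyperbolicity.

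Section~\ref{s.statements} contains the statements and Section~\ref{s.prelim} the background. Upper bounds for the derivatives are proved in Section~\ref{s.upper} and lower bounds in Section~\ref{s.lower}. The main theorems are deduced in Section~\ref{s.proofs}, and Section~\ref{s.examples} gives examples.

\section{Statement of the main results}\label{s.statements}

\subsection{Setting}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\ge1$, with normalized volume $\vol$. Unless we say otherwise, maps and observables are $C^\infty$, and spaces of maps carry the $C^\infty$ topology. A \emph{path} is a family $(f_t)_{|t|\le1}$ that is smooth in $(t,x)$. A \emph{smooth measure} is a probability with a smooth density.

An open set $U$ is a \emph{trapping region} for a diffeomorphism $f$ if $f(\overline U)\subset U$. We allow $U=M$, and write $\Lambda_f=\bigcap_{n\ge0}f^n(\overline U)$. This set is a \emph{robustly transitive attractor} if $\Lambda_g$ is transitive for every $C^1$ diffeomorphism $g$ that is $C^1$-close to $f$. It is a \emph{hyperbolic attractor} if it is transitive and uniformly hyperbolic. A \emph{basic set} is a transitive, locally maximal hyperbolic set.

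Given a path, a probability $m$ and an observable $\psi$, we consider
\[
R_n(t)=\int\psi\circ f_t^n\,dm
\qquad\text{and}\qquad
\mu_{t,p}=p\sum_{n\ge0}(1-p)^n(f_t^n)_*m,\quad 0<p<1.
\]
Thus $\mu_{t,p}$ is the stationary state of the system that follows $f_t$ and, at each step, restarts from $m$ with probability $p$.

\subsection{Autonomous perturbations}

\begin{maintheorem}\label{thm:A}
Let $\Lambda_f\subset U$ be a robustly transitive attractor. Let $m$ be a smooth measure supported in $U$ whose density is positive on $\Lambda_f$. The following are equivalent:
\begin{itemize}
\item[(i)] $\Lambda_f$ is uniformly hyperbolic;
\item[(ii)] for every path in some $C^1$-neighborhood of $f$, every $\psi$ and every $k$, one has $\sup_n\|R_n\|_{C^k}<\infty$;
\item[(iii)] for every path in some $C^1$-neighborhood of $f$ and every $\psi$, the function $t\mapsto\int\psi\,d\mu_{t,p}$ is $C^\infty$ for a set of $p$ of positive Lebesgue measure.
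\end{itemize}
\end{maintheorem}

Behind this lies a quantitative obstruction, which holds in the $C^\infty$ topology. Two basic sets $\Lambda_1,\Lambda_2$, possibly equal, have a \emph{non-transverse intersection} if there are $a_i\in\Lambda_i$ and $z\in W^u(a_1)\cap W^s(a_2)$ with $T_zW^u(a_1)+T_zW^s(a_2)\neq T_zM$.

\begin{maintheorem}\label{thm:B}
Suppose that two infinite basic sets $\Lambda_1,\Lambda_2$ of a diffeomorphism $f$ have a non-transverse intersection. Let $m$ be a smooth measure with positive density on $\Lambda_1$. There are $\theta,K>0$ with the following properties.
\begin{itemize}
\item[(1)] Every neighborhood of $f$ contains a path such that, for some $\psi$,
\begin{equation}\label{eq:growth}
\limsup_{n\to\infty}\frac1n\log\|R_n\|_{C^k}\ge\theta k-K\qquad\text{for all }k\ge1.
\end{equation}
\item[(2)] Suppose that the continuations of $\Lambda_1,\Lambda_2$ have a non-transverse intersection for all maps near $f$. Then $f$ has a neighborhood $\cV$ such that \eqref{eq:growth} holds on every parameter interval, for a residual set of pairs formed by a path in $\cV$ and an observable.
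\end{itemize}
Whenever \eqref{eq:growth} holds, $t\mapsto\int\psi\,d\mu_{t,p}$ fails to be $C^\infty$ for almost every $p$.
\end{maintheorem}

\subsection{Time-dependent perturbations}

\begin{definition}
A probability $m$ has \emph{smooth response to forcing} at $f$ if $f$ has a neighborhood $\cU$ with the following property. For every compact set $\cB$ of paths in $\cU$, every $\psi$ and every $k$, the functions
\[
t\mapsto\int\psi\circ f_{n,t}\circ\dots\circ f_{1,t}\,dm,
\qquad n\ge1,\quad (f_{j,t})_t\in\cB,
\]
form a bounded subset of $C^k([-1,1])$.
\end{definition}

The next two theorems assume no transitivity, domination or genericity, and use only $C^\infty$-small perturbations.

\begin{maintheorem}\label{thm:C}
An invariant probability of a diffeomorphism $f$ has smooth response to forcing if and only if it is a finite convex combination of SRB measures of hyperbolic attractors of $f$.
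\end{maintheorem}

\begin{maintheorem}\label{thm:D}
The volume has smooth response to forcing at a diffeomorphism $f$ if and only if $f$ satisfies Axiom A and the strong transversality condition.
\end{maintheorem}

By \cite{Ro76,Ma87}, the last condition is equivalent to $C^1$ structural stability.

\subsection{Non-uniformly expanding maps}

The method also applies to the transfer operators $\cL_{g,\phi}u(x)=\sum_{g(y)=x}e^{\phi(y)}u(y)$ of local diffeomorphisms. These are not normalized, so boundedness is replaced by a growth rate independent of the order of the derivative.

\begin{maintheorem}\label{thm:E}
Let $f$ be a transitive local diffeomorphism that has an invariant probability with only positive Lyapunov exponents. Let $\phi$ be any smooth potential. Then $f$ is uniformly expanding if and only if there are a neighborhood $\cU$ of $f$ and $\Gamma>0$ with the following property. For every compact set $\cB$ of paths in $\cU$, all smooth $u,\psi$ and every $k$, there is $C$ such that
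\[
\Big\|t\mapsto\int\psi\,\cL_{f_{n,t},\phi}\cdots\cL_{f_{1,t},\phi}u\;d\vol\Big\|_{C^k}\le C\,\Gamma^n
\]
for all $n\ge1$ and all $(f_{j,t})_t\in\cB$.
\end{maintheorem}

\section{Preliminaries}\label{s.prelim}

\subsection{Cotangent dynamics}

The cotangent lift of a local diffeomorphism is $\hat f(x,\xi)=(f(x),(Df(x)^T)^{-1}\xi)$. A \emph{covector orbit} is a sequence $(\xi_j)_{j\in\Z}$ of non-zero covectors with $\xi_{j+1}=\hat f\xi_j$. It lies \emph{over} a set if its base points belong to that set.

If $x$ is on a stable manifold of a hyperbolic set, then $|\hat f^n\xi|$ tends to zero exponentially when $\xi$ annihilates $T_xW^s(x)$, and to infinity otherwise. The same holds for unstable manifolds as $n\to-\infty$. In particular, there is no bounded covector orbit over a hyperbolic set.

Conversely, we use the theorem of Selgrade and Sacker--Sell \cite{Se75,SS76}: a continuous invertible linear cocycle over a chain recurrent homeomorphism of a compact metric space is uniformly hyperbolic if it has no non-zero bounded orbit. It has the following known consequence; compare \cite{Ma77}.

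\begin{lemma}\label{lem:structure}
Let $U$ be a trapping region for a diffeomorphism $f$, with no bounded covector orbit over $\Lambda_f$. Then $U$ contains finitely many hyperbolic attractors. Almost every point of $U$ converges to one of them and is generic for its SRB measure. For $U=M$, the hypothesis is equivalent to Axiom A with strong transversality.
\end{lemma}

\begin{proof}
The chain recurrent points in $U$ form a compact invariant set on which $f$ is chain recurrent. So this set is hyperbolic. By shadowing and spectral decomposition it is a finite union of basic sets, and every point of $U$ lies on the stable manifold of one of its points \cite{Sh87}. The statements on almost every point follow from \cite[Chapter 4]{Bo75}.

If $U=M$, we get Axiom A. Under Axiom A every point $x$ lies on a stable and on an unstable manifold. A covector at $x$ then has a bounded orbit exactly when it annihilates $T_xW^s(x)+T_xW^u(x)$.
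\end{proof}

We also recall that, for a mixing hyperbolic attractor, the iterates of any absolutely continuous probability on the basin converge weakly to the SRB measure \cite{Ru76}.

\subsection{Semiclassical calculus}

Let $S$ be the class of symbols $a(y,\eta)$ on $\R^{2d}$, depending on a small parameter $\hbar$, that are supported in a fixed compact set and satisfy $|\partial^\alpha a|\le C_\alpha\hbar^{-|\alpha|/4}$. Put
\[
\Op(a)v(x)=(2\pi\hbar)^{-d}\iint e^{\ii(x-y)\cdot\eta/\hbar}a(y,\eta)\,dv(y)\,d\eta .
\]
Here $v$ is a finite measure on a fixed ball, with total variation $|v|$. An error is \emph{negligible} if its $L^2$ norm is $O(\hbar^J)|v|$ for every $J$. The following facts hold up to negligible errors, uniformly over bounded sets of symbols and maps; see \cite[Chapters 4 and 9]{Zw12} and \cite[Section 3]{DG14}.
\begin{itemize}
\item[(S1)] $\Op(a)v$ is concentrated in any fixed neighborhood of the projection of $\supp a$. Composing $\Op(a)$ with multiplication by a smooth function $w$, or with translation by $\hbar b$, gives an operator with symbol $aw$, or $ae^{-\ii b\cdot\eta}$, modulo $\hbar^{1/2}S$. Pulling $\Op(a)$ back by a diffeomorphism $F$ gives the symbol $a\circ\hat F$ modulo $\hbar^{1/2}S$.
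\item[(S2)] If $a,b\in S$, $|a|\le1$ and $|b|\ge c>0$ on $\supp a$, then for small $\hbar$ we have $\|\Op(a)v\|_{L^2}\le C\|\Op(b)v\|_{L^2}$. The constant $C$ depends only on $c$ and $d$.
\end{itemize}

\section{Differentiability results}\label{s.upper}

This section proves the following statement.

\begin{proposition}\label{prop:upper}
Let $U$ be a trapping region for a diffeomorphism $f$, with no bounded covector orbit over $\Lambda_f$. Then every smooth measure supported in $U$ has smooth response to forcing.
\end{proposition}

\subsection{A scale of norms}

For all large $N$ and every $\xi\ne0$ over $\overline U$,
\begin{equation}\label{eq:convex}
\max\{|\xi|,|\hat f^{2N}\xi|\}>4|\hat f^N\xi|.
\end{equation}
Otherwise there are arbitrarily long orbit segments $(\xi_j)_{|j|\le N}$ over $\overline U$ with $|\xi_{\pm N}|\le4|\xi_0|$. Let $j_N$ maximize $|\xi_j|$. If $|\xi_{j_N}|/|\xi_0|$ is bounded along a subsequence, center the segments at $0$. If not, then $N-|j_N|\to\infty$, and we center them at $j_N$. After normalization, a limit is a bounded covector orbit over $\Lambda_f$, a contradiction.

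We will bound the parameter derivatives of the evolved density as distributions. So we may group the maps in blocks of $N$ and absorb the last incomplete block into the observable. Replacing $f$ by a power, we assume that $N=1$ and that the attractors of Lemma~\ref{lem:structure} are mixing.

Put $\vartheta(\xi)=|\hat f\xi|/|\xi|$. By \eqref{eq:convex}, $\vartheta(\xi)\ge1/4$ implies $\vartheta(\hat f\xi)>4$. Take a smooth non-increasing function $b$ with $b=1$ on $(0,1/2]$, $b(2)=0$ and $b=-1$ on $[3,\infty)$. Set
\[
\mathfrak m=b\circ\vartheta,\qquad W(\xi)=|\xi|^{\mathfrak m(\xi)}.
\]
If $g$ is $C^1$-close to $f$, then for large $\xi$ over a neighborhood of $\overline U$,
\begin{equation}\label{eq:escape}
\mathfrak m(\hat g\xi)\le\mathfrak m(\xi)\qquad\text{and}\qquad W(\hat g\xi)\le\tfrac23W(\xi).
\end{equation}
Indeed, if $\vartheta(\xi)\le1/3$, then $\mathfrak m(\xi)=1$ and $|\hat g\xi|\le|\xi|/2$. Otherwise $\mathfrak m(\hat g\xi)=-1$. In that case either $\vartheta(\xi)\le2$ and $W(\xi)\ge1$, or $|\hat g\xi|\ge\frac32|\xi|$.

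We use the calculus of variable order from \cite{FRS08}. Let $P_s$ be an invertible pseudodifferential operator with principal symbol $W^s$. Define the Hilbert norms
\[
\|u\|_j=\|P_su\|_{H^{-j}},\qquad j\ge0.
\]
The norm $\|\cdot\|_j$ dominates that of $H^{-s-j}$. A differential operator of order $l$ is bounded from $\|\cdot\|_j$ to $\|\cdot\|_{j+l}$.

For a smooth function $0\le a\le1$, let $Q_gu=g_*(au)$ act on densities supported in $U$. By Egorov's theorem, $Q_g$ in the norm $\|\cdot\|_j$ is conjugate to the product of a unitary operator on $L^2$ and a pseudodifferential operator. By \eqref{eq:escape} the latter has order zero, and its principal symbol is at most $C_1^{j+1}(2/3)^s$ at infinity. Here $C_1$ depends only on $C^1$ bounds for $g^{\pm1}$.

Given $k$, choose $s=s(k)\ge s(0)$ so that this bound is less than $1/4$ for $j\le k$. The pseudodifferential operator is then a smoothing operator plus one of norm at most $1/2$. Writing $\|\cdot\|_w$ for the norm of $H^{-s-k-d}$, we obtain
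\begin{equation}\label{eq:LY}
\|Q_gu\|_j\le\tfrac12\|u\|_j+C\|u\|_w,\qquad u\in C_c^\infty(U),\quad0\le j\le k.
\end{equation}
For each $k$, the constant $C$ depends on finitely many derivatives of $g$. The unit balls of $\|\cdot\|_j$ and of $L^1$ are precompact for $\|\cdot\|_w$.

\subsection{Estimates for compositions}

Choose disjoint trapping regions $O_i\subset U$ for the attractors, each inside the corresponding basin, and put $O=\bigcup O_i$. Take $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$ and $\zeta=1$ near the attractors. We consider three choices of $a$ and of a space $V$, invariant under $Q_g$ for all $g$ near $f$:
\begin{enumerate}
\item $a=1$ and $V=C_c^\infty(U)$;
\item $a=1$ and $V=\{u\in C_c^\infty(O):\int_{O_i}u=0\text{ for all }i\}$;
\item $a=1-\zeta$ and $V=C_c^\infty(U)$.
\end{enumerate}

\begin{lemma}\label{lem:products}
There is a neighborhood $\cU$ of $f$, independent of $k$, with the following property. For $j\le k$, and uniformly for $g_1,g_2,\dots$ in a compact subset of $\cU$, the norm of $Q_{g_n}\cdots Q_{g_1}$ on $(V,\|\cdot\|_j)$ is bounded in case (1). It decays exponentially in cases (2) and (3).
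\end{lemma}

\begin{proof}
By precompactness there is a finite dimensional space $E\subset V$ such that $C\|u\|_w\le\frac14\|u\|_j$ for all $u\in V$ orthogonal to $E$. Let $\Pi$ be the orthogonal projection onto $E$. Put $r_0=u$ and $r_{i+1}=Q_{g_{i+1}}(1-\Pi)r_i$. By \eqref{eq:LY}, $\|r_i\|_j\le(3/4)^i\|u\|_j$, and
\[
Q_{g_n}\cdots Q_{g_1}u=r_n+\sum_{i<n}Q_{g_n}\cdots Q_{g_{i+1}}\Pi r_i .
\]
Let $\beta_l$ be the supremum of $\|Q_{g_l}\cdots Q_{g_1}v\|_w$ over the allowed sequences and the unit vectors $v\in E$. Use the last identity to bound the weak norms, and then iterate \eqref{eq:LY}. This gives
\begin{equation}\label{eq:beta}
\|Q_{g_n}\cdots Q_{g_1}|_V\|_j\le C'(3/4)^n+C'\sum_{l<n}(3/4)^{n-l}\beta_l .
\end{equation}
The $\beta_l$ are bounded because $Q_g$ does not increase the $L^1$ norm. This settles case (1).

In cases (2) and (3), first take $k=0$. Then $C$, $C'$ and $E$ can be chosen uniformly on a neighborhood of $f$. For the constant sequence $f$ we have $\beta_l\to0$. This follows from mixing in case (2), and in case (3) from the fact that almost every orbit enters $\{\zeta=1\}$. So the right side of \eqref{eq:beta} is less than $1/4$ for some $n$. For this $n$ it stays below $1/2$ for all sequences in a smaller neighborhood $\cU$. This gives exponential decay for $k=0$.

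For any $k$, the norm just used dominates $\|\cdot\|_w$, and $E$ is a finite dimensional subspace of $V$. Hence $\beta_l$ decays exponentially, and \eqref{eq:beta} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $u$ be the initial density, $L_i=(f_{i,t})_*$ and $Q_i=L_i(1-\zeta)$. Put $v_i=Q_i\cdots Q_1u$. Then
\begin{equation}\label{eq:split}
L_n\cdots L_1u=v_n+\sum_{i<n}L_n\cdots L_{i+1}(\zeta v_i).
\end{equation}
The derivative $\partial_t^lL_i$ is $L_i$ followed by a differential operator of order $l$. So it is bounded from $\|\cdot\|_j$ to $\|\cdot\|_{j+l}$ when $j+l\le k$. By Leibniz's rule and case (3), $\|\partial_t^lv_i\|_l$ decays exponentially in $i$ for $l\le k$.

For $l\ge1$, the operator $\partial_t^lL_i$ maps $C_c^\infty(O)$ into the space of case (2), since the mass in each trapping region is preserved. Expand $\partial_t^l(L_n\cdots L_{i+1})$ on $C_c^\infty(O)$. At most $(n-i'+1)^l$ terms have their first differentiated factor at time $i'$. By cases (1) and (2), each has norm $O(e^{-c(n-i')})$ from $\|\cdot\|_j$ to $\|\cdot\|_{j+l}$. Their sum over $i'$ is therefore bounded.

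It follows that the first $k$ derivatives of \eqref{eq:split} are bounded in $\|\cdot\|_k$, uniformly in $n$.
\end{proof}

\section{Non-differentiability results}\label{s.lower}

Fix a compact set $\cK$ of local diffeomorphisms. For a finite signed measure $u$ let $T_gu=g_*(w_gu)$, where either $w_g=1$ or $w_g=e^\phi|\det Dg|$. In the second case $T_g$ acts on densities as $\cL_{g,\phi}$.

We work in exponential charts with orthonormal coordinates, centered at the point in question. A \emph{kick} at $x$ of radius $\rho$ is a diffeomorphism supported in $B(x,\rho)$. In the chart we write it as $\mathrm{id}+V$, and we call $\|V\|_{C^r}$ its \emph{$C^r$ size}.

Fix a smooth radial function $0\le\chi\le1$ on $\R^d$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. For $\xi\in T_x^*M$ define, in the chart at $x$,
\[
N_\sigma(u,\xi)=\Big\|\chi\Big(\frac{D-\xi}{\sigma|\xi|}\Big)\big(\chi(\cdot/\sigma)\,u\big)\Big\|_{L^2(\R^d)},\qquad D=-\ii\partial .
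\]
This measures the part of $u$ that lies near $x$ and oscillates with frequency near $\xi$.

\subsection{Steering an oscillation}

\begin{lemma}\label{lem:step}
For each $k\ge1$ there is $c_k\in(0,1]$ such that the following holds for small $\rho$. Let $g\in\cK$, $\xi\in T_x^*M$, $\lambda=|\xi|$ and $\lambda^{-1/4}\le\sigma\le\rho^2$. Put $\delta=\pi/(\sigma\lambda)$. For every measure $u$ there are kicks $h^t$ at $x$ of radius $\rho$, for $|t|\le3$, such that
\[
u'=\sum_{l=0}^k(-1)^{k-l}\binom kl T_{g\circ h^{l\delta}}u
\]
satisfies
\[
N_\sigma(u',\hat g\xi)\ge c_kN_\sigma(u,\xi)-C_{k,J}\lambda^{-J}|u|\qquad\text{for all }J.
\]
In the chart the kicks are affine in $t$, and for every $r$ their $C^r$ size is at most $C_r\sigma\rho^{-r}$. The constant $c_k$ depends on $\cK$ only through bounds for $g$ in $C^2$ and for $Dg^{-1}$.
\end{lemma}

\begin{proof}
Put $\hbar=1/\lambda$ and $\be=\xi/\lambda$. Let $G$ be $g$ in the charts at $x$ and $g(x)$, and let $v$ be the restriction of $u$ to $B(x,\rho)$. Then $N_\sigma(u,\xi)=\|\Op(a)v\|_{L^2}$, where
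\[
a(y,\eta)=\chi(y/\sigma)\chi((\eta-\be)/\sigma)\in S.
\]
Likewise $N_\sigma(\cdot,\hat g\xi)$ is given by a symbol $a'\in S$ that equals $1$ on a ball of radius $c\sigma$ about $\hat G(0,\be)$.

Cover $\supp a$ by balls $Z_i$ of radius $c'\sigma$, with centers $(y_i,\eta_i)\in\supp a$. Write $a=\sum a_i$, where $a_i\in S$ is supported in $Z_i$ and $0\le a_i\le1$. This can be done with a number of balls depending only on $c'$ and $d$. Set
\[
H_i(y)=A_i(y-y_i),\qquad A_i^T=I+(\eta_i-\be)\be^T,\qquad F_i=G\circ H_i .
\]
The affine map $H_i$ is $O(\sigma)$-close to the identity, and $\hat H_i(y_i,\eta_i)=(0,\be)$. The maps $\hat F_i$ are uniformly Lipschitz on bounded sets. So we can fix $c'$ such that $a'\circ\hat F_i=1$ on $Z_i$.

Define
\[
h_i^t(y)=y+\chi(2y/\rho)\big(H_i(y+t\sigma\be)-y\big).
\]
These maps have the stated size, and they are diffeomorphisms because $\sigma/\rho\le\rho$. Let $u_i'$ be the measure $u'$ built from $h_i^t$.

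The coefficients in $u_i'$ add up to zero, so $u_i'$ depends only on $v$. The spatial cutoff in $a'$ sees only the images of points with $|y|\le C\sigma<\rho/2$. In computing $\Op(a')u_i'$ we may therefore replace $h_i^{l\delta}$ by $H_i\circ\tau^l$, where $\tau(y)=y+\pi\hbar\be$. As distributions in the charts,
\[
T_{F_i\circ\tau^l}v=(w_{i,l}\,\tau^l_*v)\circ F_i^{-1}.
\]
Here the $w_{i,l}$ are uniformly smooth and bounded away from zero, and $w_{i,l}-w_{i,0}=O(\hbar)$ in $C^\infty$. By (S1), near the origin $(\Op(a')u_i')\circ F_i$ equals $\Op(b_i)v$ up to a negligible error, where
\[
b_i=(a'\circ\hat F_i)\,w_{i,0}\,\big(e^{-\ii\pi\be\cdot\eta}-1\big)^k\quad\text{modulo }\hbar^{1/2}S .
\]
On $Z_i$ we have $\be\cdot\eta=1+O(\sigma)$, so $|b_i|$ is bounded below there. By (S2),
\[
\|\Op(a_i)v\|_{L^2}\le CN_\sigma(u_i',\hat g\xi)+O(\hbar^J)|u|.
\]
Sum over $i$, and choose the index for which $N_\sigma(u_i',\hat g\xi)$ is largest.
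\end{proof}

\subsection{Amplifying segments}

A \emph{segment} of length $n$ consists of maps $g_0,\dots,g_{n-1}\in\cK$ and covectors $\xi_j\in T^*_{x_j}M$ with $\xi_{j+1}=\hat g_j\xi_j$. It is \emph{$(\theta,C_0)$-amplifying} if
\[
|\xi_j|\ge1\ \text{ for all }j,\qquad|\xi_0|,|\xi_n|\le C_0,\qquad|\xi_q|\ge e^{\theta n}\ \text{ for some }q.
\]

\begin{lemma}\label{lem:segments}
Suppose that $\xi_{j+1}=\hat g_j\xi_j\ne0$ and $|\xi_j|\le Ce^{-\kappa|j|}$ for all $j\in\Z$, with $g_j\in\cK$ and $\kappa>0$. Then, after rescaling, this sequence contains $(\kappa/3,C_0)$-amplifying segments on intervals $[-a,b]$ with $a,b\to\infty$ and $C_0$ fixed.
\end{lemma}

\begin{proof}
For large $\Omega$, let $a,b$ be the least positive integers with $|\xi_{-a}|,|\xi_b|\le1/\Omega$. Then $a+b\le2\kappa^{-1}\log(C\Omega)+2$. Multiply the covectors by $C_0\Omega$, where $C_0$ bounds $\|Dg^{\pm1}\|$ on $\cK$.
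\end{proof}

Suppose we are given kicks $h_j$ at $x_j$ for $0\le j<n$, $j\neq q$, and a family of kicks $h_q^t$ at $x_q$. For $\alpha=(\alpha_j)_{j\ne q}\in\{0,1\}^{n-1}$, let $h_j^{\alpha,t}$ be $h_j$ if $\alpha_j=1$ and the identity if $\alpha_j=0$. Let $h_q^{\alpha,t}=h_q^t$. For a step $\delta>0$, define the mixed difference
\[
\Delta F=\sum_\alpha\sum_{l=0}^k(-1)^{n-1-|\alpha|+k-l}\binom klF(\alpha,l\delta).
\]

\begin{proposition}\label{prop:lower}
There is $K$, depending only on $c_1$, with the following property. Given $\theta,C_0>0$ and $k,r\ge1$, there is $\eta>0$ such that every sufficiently long $(\theta,C_0)$-amplifying segment admits
\begin{itemize}
\item kicks as above, of radius $\rho=e^{-\eta n}$ and $C^r$ size at most $C_r\rho$, with $h_q^t$ affine in $t\in[-3,3]$,
\item a step $\delta\le e^{-\theta n}$, and a real observable $\psi$ with $\|\psi\|_{C^r}\le1$,
\end{itemize}
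for which
\[
F(\alpha,t)=\int\psi\;d\big(T_{g_{n-1}\circ h_{n-1}^{\alpha,t}}\cdots T_{g_0\circ h_0^{\alpha,t}}u_0\big)
\quad\text{satisfies}\quad|\Delta F|\ge e^{-Kn}.
\]
This holds in each of two cases:
\begin{itemize}
\item[(a)] $w_g=1$, and $u_0$ is any prescribed probability with $u_0(B(x_0,s))\ge s^d/C_0$ for $0<s\le1/C_0$;
\item[(b)] the weight is either of the two, and $u_0$ has a suitably chosen real smooth density of $C^r$ norm at most $1$.
\end{itemize}
Consequently, for some $\alpha$ and some $t_*\in[0,1]$,
\begin{equation}\label{eq:derivative}
|\partial_t^kF(\alpha,t_*)|\ge e^{(\theta k-K-1)n}.
\end{equation}
\end{proposition}

The essential point is that $K$ depends on neither $k$ nor $r$.

\begin{proof}
Put
\[
\varepsilon=\frac1{4(r+d+1)},\qquad\sigma=e^{-\varepsilon n/(2d+2)},\qquad\rho=\sigma^{1/(r+1)}.
\]
Multiply all covectors by $e^{\varepsilon n}$, and write $\lambda_j=|\xi_j|$. Then $\lambda_j^{-1/4}\le\sigma\le\rho^2$ and $\lambda_0,\lambda_1,\lambda_n\le Ce^{\varepsilon n}$. For large $n$ we have $0<q<n$ and $\delta:=\pi/(\sigma\lambda_q)\le e^{-\theta n}$.

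\smallskip
\emph{Creating the oscillation.} Fix a real Schwartz function $b$ with $b(0)=1$ and Fourier transform supported in the unit ball. Let $\Phi_\xi(y)=\chi(y/\sigma)b(y)e^{-\ii\xi\cdot y}$. When $\sigma|\xi|\ge1$, the Fourier multiplier in $N_\sigma$ fixes $be^{\ii\xi\cdot y}$. Hence
\begin{equation}\label{eq:test}
\Big|\int\Phi_\xi\,du\Big|\le\|b\|_{L^2}N_\sigma(u,\xi).
\end{equation}

In case (b), take $u_0=e^{-n}\chi(y/\sigma)\omega(\xi_0\cdot y)\,dy$, where $\omega$ is $\cos$ or $\sin$. By \eqref{eq:test}, one of these choices gives $N_\sigma(u_0,\xi_0)\ge ce^{-n}\sigma^d\ge e^{-2n}$.

In case (a), work in the chart at $x_1$ and let
\[
\tilde h(y)=y+e^{-n}\chi(y/2\sigma)\,\omega(\xi_1\cdot y)\,\xi_1/\lambda_1 .
\]
Define the kick $h_0$ by $g_0\circ h_0=\tilde h\circ g_0$ on $B(x_0,\rho)$. Its $C^r$ size is $O(e^{-n}\lambda_1^r)$, which is less than $\rho$. Put
\[
u_1=(T_{g_0\circ h_0}-T_{g_0})u_0=\tilde h_*\nu-\nu,\qquad\nu=(g_0)_*(u_0|_{B(x_0,\rho)}).
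\]
Let $I_\omega=\int\Phi_{\xi_1}du_1$. Taylor's formula gives
\[
I_{\cos}+\ii I_{\sin}=-\ii e^{-n}\lambda_1\int\chi(y/\sigma)b(y)\,d\nu+O\big(e^{-n}\sigma^{-1}+e^{-2n}\lambda_1^2\big).
\]
The integral is at least $c\sigma^d$. The main term dominates, since $\lambda_1\sigma^{d+1}\ge e^{\varepsilon n/2}$ and $e^{-n}\lambda_1\sigma^{-d}\to0$. So one choice of $\omega$ gives $N_\sigma(u_1,\xi_1)\ge e^{-2n}$.

\smallskip
\emph{Transporting it.} At each remaining time $j$, apply Lemma~\ref{lem:step} to $u_j,g_j,\xi_j$ and put $u_{j+1}=u_j'$. Use the order $k$ when $j=q$, and the order $1$ otherwise. We have $|u_j|\le2^kC^n$ for all $j$. Choose $J$ with $Ce^{-\varepsilon J}\le c_1e^{-3}$. Then for large $n$,
\[
N_\sigma(u_n,\xi_n)\ge c_kc_1^ne^{-2n}-O\big(nc_1^ne^{-3n}\big)\ge\tfrac12c_kc_1^ne^{-2n}.
\]

\smallskip
\emph{Observing it.} By duality, $N_\sigma(u_n,\xi_n)=\int\psi_0\,du_n$. Here $\psi_0$ is $\chi(\cdot/\sigma)$ times a function of $L^2$ norm at most $1$ with frequencies at most $2\lambda_n$. Thus $\|\psi_0\|_{C^r}\le C\lambda_n^{r+d}\le Ce^{n/4}$. Let $\psi$ be the normalized real or imaginary part of $\psi_0$.

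Expanding the product of differences that defines $u_n$ shows that $\int\psi\,du_n=\Delta F$. So we may take $K=3-\log c_1$. Finally, $|\Delta F|\le2^n\delta^k\max_{\alpha,\,0\le t\le k\delta}|\partial_t^kF|$, which gives \eqref{eq:derivative}.
\end{proof}

\subsection{Removing the dependence on time}

When all kicks act at all times, orbits may meet them in the wrong order or more than once. The mixed difference removes these orbits exactly.

\begin{lemma}\label{lem:isolation}
Suppose that $g_j=g$ for all $j$ and that the balls $B_j=B(x_j,\rho)$, $0\le j<n$, are disjoint. Suppose also that $g(B_i)\cap B_j=\emptyset$ unless $j=i+1$. Put $g_{\alpha,t}=g\circ h_0^{\alpha,t}\circ\dots\circ h_{n-1}^{\alpha,t}$. Then
\[
\Delta\big(T_{g_{\alpha,t}}^{\,n}\big)=\Delta\big(T_{g\circ h_{n-1}^{\alpha,t}}\cdots T_{g\circ h_0^{\alpha,t}}\big).
\]
\end{lemma}

\begin{proof}
Let $D_j=T_{g\circ h_j^{\alpha,t}}-T_g$. This operator depends only on $\alpha_j$, or only on $t$ if $j=q$. It annihilates measures carried by the complement of $B_j$, and its values are carried by $g(B_j)$. Hence
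\[
T_{g_{\alpha,t}}=T_g+\sum_jD_j,\qquad D_jD_i=0\ \text{ unless }j=i+1.
\]
Expand the $n$th power into words of length $n$. The difference $\Delta$ annihilates every word that omits some $D_j$. In the other words each $D_j$ occurs exactly once and $T_g$ does not occur. All of these vanish except possibly $D_{n-1}\cdots D_0$. So the left side is $\Delta(D_{n-1}\cdots D_0)$. Expanding the right side gives the same expression.
\end{proof}

To apply this with $\rho=e^{-\eta n}$ we need orbits that return to themselves slowly.

\begin{lemma}\label{lem:slow}
Under the hypotheses of Theorem~\ref{thm:B}, there are diffeomorphisms $g$ arbitrarily close to $f$, equal to $f$ near $\Lambda_1\cup\Lambda_2$, with a covector orbit $\xi_j\in T_{x_j}^*M$ such that $\dist(x_j,\Lambda_1)\to0$ as $j\to-\infty$, and
\[
|\xi_j|\le Ce^{-\kappa|j|},\qquad\dist(x_i,x_j)\ge c\,(|i|+|j|)^{-A}\quad(i\ne j).
\]
Here $c,C,A>0$, and $\kappa>0$ depends only on the hyperbolicity rates of $\Lambda_1,\Lambda_2$.
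\end{lemma}

\begin{proof}
Let $\nu$ be the maximal entropy measure of an infinite basic set, and let $h>0$ be its entropy. Small dynamical balls of length $l$ have measure at most $Ce^{-hl}$, and $f^l$ has at most $Ce^{hl}$ fixed points in the set \cite{Bo75}. We claim that, for some $\beta>0$ and all $x$, $s>0$ and $l\ge1$,
\begin{equation}\label{eq:returns}
\nu(B(x,s))\le Cs^\beta,\qquad\nu\{y:\dist(y,f^ly)<s\}\le Cs^\beta .
\end{equation}
A ball of small radius $s$ lies in a dynamical ball of length $l'=\lfloor c\log(1/s)\rfloor$, which gives the first bound. If $\dist(y,f^ly)<s$, Anosov's closing lemma gives a fixed point of $f^l$ whose orbit is $Cs$-close to that of $y$ up to time $l$. If $c$ is small, $y$ lies in the dynamical ball of length $l+l'$ of this point. These balls have total measure at most $Ce^{-hl'}$, which gives the second bound.

Choose $y'\in\Lambda_1$ and $y''\in\Lambda_2$ independently, according to the maximal entropy measures. Put $y_j=f^jy'$ for $j\le0$ and $y_j=f^jy''$ for $j>0$. By \eqref{eq:returns} and the Borel--Cantelli lemma, almost surely
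\begin{equation}\label{eq:gaps}
\dist(y_i,y_j)\ge|j|^{-3/\beta}
\end{equation}
for all but finitely many pairs $i\ne j$ with $|i|\le|j|$. The measures have full support, so such $(y',y'')$ exist arbitrarily near $(a_1,a_2)$.

Let $\xi\neq0$ annihilate $T_zW^u(a_1)+T_zW^s(a_2)$. Its orbit is bounded, so $z\notin\Lambda_1\cup\Lambda_2$. Fix a closed ball $B$ about $z$ that misses the compact set $\Lambda_1\cup\Lambda_2\cup\{f^jz:j\neq0\}$. By continuity of the invariant manifolds, there are covectors $(z',\xi')$ conormal to $W^u(y')$ and $(z'',\xi'')$ conormal to $W^s(y'')$, as close to $(z,\xi)$ as we wish. Moreover, the negative iterates of $z'$ and the positive iterates of $z''$ avoid $B$.

Cutting off an affine map gives a diffeomorphism $H$, supported in $B$ and $C^\infty$-close to the identity, with $\hat H(z',\xi')=(z'',\xi'')$. Let $g=f\circ H$, and let $(x_j,\xi_j)$ be the $\hat g$-orbit of $(z',\xi')$. Both $|\xi_j|$ and $\dist(x_j,y_j)$ decay exponentially in $|j|$.

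It remains to separate the points. Let $i\ne j$ and $|i|\le|j|$, with $|j|$ large, and fix a large constant $L$. If $|i|\ge L\log|j|$, then \eqref{eq:gaps} gives $\dist(x_i,x_j)\ge\frac12|j|^{-3/\beta}$. Suppose that $|i|<L\log|j|$. Since $g$ is bi-Lipschitz and $x_0\notin\Lambda_1\cup\Lambda_2$, the distance from $x_i$ to $\Lambda_1\cup\Lambda_2$ is at least a negative power of $|j|$. The distance from $x_j$ to this set is exponentially small, so the bound follows again. The finitely many remaining pairs consist of distinct points, because the orbit is not periodic.
\end{proof}

\section{Smooth response and stability}\label{s.proofs}

\subsection{Autonomous perturbations}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take a small neighborhood $\cV$ of $f$. On it, the rate $\kappa$ for the continuations of $\Lambda_1,\Lambda_2$ and the constant $K$ of Proposition~\ref{prop:lower} are uniform. The density of $m$ is also bounded below near the continuation of $\Lambda_1$. Put $\theta=\kappa/3$. Call $g\in\cV$ \emph{good} if it has a covector orbit as in Lemma~\ref{lem:slow}.

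\smallskip
\emph{Claim.} Let $(f_t)$ be a path with $f_{t_0}$ good, let $I$ be an open interval containing $t_0$, and fix $k$ and an observable $\psi_0$. There are arbitrarily small perturbations of the path and of $\psi_0$, leaving the path unchanged outside $I$, and arbitrarily large $n$, such that
\[
|R_n^{(k)}(t_0)|>e^{(\theta k-K-3)n}.
\]

Put $g=f_{t_0}$, and let $r$ be as large as the required smallness demands. Apply Lemma~\ref{lem:segments} and Proposition~\ref{prop:lower}(a), with $\cK=\{g\}$ and $u_0=m$. The points of the segment are polynomially separated and $\rho$ is exponentially small. So Lemma~\ref{lem:isolation} applies for large $n$. The function
\[
F(\alpha,\tau)=\int\psi\circ g_{\alpha,\tau}^n\,dm
\]
therefore satisfies $|\Delta F|\ge e^{-Kn}$, and hence \eqref{eq:derivative} at some $(\alpha,\tau_*)$.

Write $g_{\alpha,\tau}=g\circ(\mathrm{id}+V^\tau)$ in the disjoint charts. Fix a cutoff $\beta(t)$, supported in $I$ and equal to $1$ near $t_0$. For $|s|\le1$ consider the path
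\[
t\mapsto f_t\circ\big(\mathrm{id}+\beta(t)V^{\tau_*+s(t-t_0)}\big).
\]
It tends to $(f_t)$ in $C^r$ as $n\to\infty$. For the observable $\psi$, the value $R_n^{(k)}(t_0)$ is a polynomial of degree $k$ in $s$, with leading coefficient $\partial_\tau^kF(\alpha,\tau_*)$. For some $|s|\le1$ its modulus is thus at least $2^{-k}e^{(\theta k-K-1)n}$. One of the observables $\psi_0$ and $\psi_0+e^{-n}\psi$ then proves the claim.

\smallskip
For fixed $k$, $I$ and $n_0$, consider the pairs of a path and an observable with
\[
\|R_n\|_{C^k(I)}>e^{(\theta k-K-3)n}\quad\text{for some }n\ge n_0 .
\]
They form an open set. In case (2), Lemma~\ref{lem:slow} lets us perturb any path in $\cV$ so that it passes through a good map at a time in $I$. By the claim this open set is dense. Intersecting over $k$, $n_0$ and rational intervals proves (2), with $K+3$ in place of $K$.

For (1), take a good map $g$ in the given open neighborhood. Among paths in that neighborhood, consider the closure of the set of paths equal to $g$ for $t$ near $0$. This is a Baire space. The same argument applies in it, using the claim on small intervals away from $0$ on which the path equals $g$.

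For the last assertion, put $G(z,t)=\sum_nz^nR_n(t)$ for $|z|<1$. Suppose that $G(z,\cdot)$ is $C^\infty$ for all $z$ in a set $E\subset(0,r_0)$ of positive measure, where $1/2<r_0<1$. Write $\Delta_\delta^l$ for the $l$th difference in $t$ with step $\delta$. For each $l$ there is a compact set $E_l\subset E$, with $|E_l|\ge|E|/2$, on which
\[
|\Delta_\delta^lG(z,t)|\le C_l\delta^l
\]
for all admissible $t$ and $\delta$. The logarithmic capacity of $E_l$ is at least $|E|/8$.

Apply the two-constants theorem in the disc of radius $(1+r_0)/2$, where $G$ is bounded. It gives $\gamma\in(0,1)$, independent of $l$, such that $|\Delta^l_\delta G(z,t)|\le C_l'\delta^{\gamma l}$ for $|z|\le1/2$. By Cauchy's estimate, $|\Delta_\delta^lR_n|\le C_l'2^n\delta^{\gamma l}$. Take $\gamma l>k$. The characterization of H\"older--Zygmund spaces by finite differences gives $\|R_n\|_{C^k}\le C_k2^n$. This contradicts \eqref{eq:growth} for large $k$. Since $\int\psi\,d\mu_{t,p}=pG(1-p,t)$, the proof is complete.
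\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $\Lambda_f$ is hyperbolic, then so is $\Lambda_g$ for $g$ in a $C^1$-neighborhood. Proposition~\ref{prop:upper} applies at every point of a path in that neighborhood, and compactness of the path gives (ii). Summing the series shows that (ii) implies (iii).

Suppose that $\Lambda_f$ is not hyperbolic. We use two standard facts on robustly transitive sets; see also \cite{BDV05}.
\begin{itemize}
\item Some $g$ arbitrarily $C^1$-close to $f$ has hyperbolic periodic points $P,Q\in\Lambda_g$ with $\dim W^u(P)<\dim W^u(Q)$. This is due to Ma\~n\'e \cite{Ma82}. Otherwise Franks' lemma makes all periodic points in $U$ robustly hyperbolic, of a single index. They then induce a dominated splitting on $\Lambda_f$, which is hyperbolic by the ergodic closing lemma.
\item Given two saddle orbits in a transitive set other than a periodic orbit, a $C^1$-small perturbation creates an orbit going from the first to the second. The two saddle orbits may coincide. This is a consequence of Hayashi's connecting lemma \cite{Ha97}.
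\end{itemize}
Transitivity is robust, so the second fact can be used repeatedly. First create transverse homoclinic points for the orbits of $P$ and $Q$. Then connect the unstable manifold of the first orbit to the stable manifold of the second. Approximate the resulting map by a smooth one, and restore the connection by a small kick at one of its points.

The transverse homoclinic points persist, so $P$ and $Q$ belong to infinite basic sets. These lie in the attractor, where the density of $m$ is still positive. The connection is non-transverse because $\dim W^u(P)+\dim W^s(Q)<d$. By Theorem~\ref{thm:B}, (iii) fails in every $C^1$-neighborhood of $f$.
\end{proof}

\subsection{Time-dependent perturbations}

\begin{lemma}\label{lem:necessary}
Let $m$ be any probability with smooth response to forcing at a diffeomorphism $f$. Then $\supp f_*m$ lies in a trapping region with no bounded covector orbit over its maximal invariant set.
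\end{lemma}

\begin{proof}
Fix a small $\rho_0>0$. Let $\cK$ consist of the maps $H\circ f$, where $H$ has the form
\[
y\mapsto y+\chi(y/\rho_0)(b+sy),\qquad|b|,|s|\le\delta_0,
\]
in some exponential chart. For small $\delta_0$, this is a compact subset of the neighborhood $\cU$ in the definition of smooth response.

For $m$-almost every $y$ we have $\liminf_{s\to0}s^{-d}m(B(y,s))>0$. Choose a finite set $Y$ of such points, such that the open $\delta_0$-balls about $f(Y)$ cover $\supp f_*m$. Let $U$ be the set of endpoints of pseudo-orbits of positive length that start in $Y$ and have jumps less than $\delta_0$. It is a trapping region containing $\supp f_*m$. By compactness, all points of its maximal invariant set $\Lambda_f$ are reached by pseudo-orbits of bounded length.

Suppose that there is a bounded covector orbit over $\Lambda_f$. Along its base orbit use the maps of $\cK$ with $b=0$, taking $s=-\delta_0$ at negative times and $s=\delta_0$ at the other times. The resulting covectors decay exponentially in both directions. Lemma~\ref{lem:segments} gives amplifying segments. Prefix to each a pseudo-orbit of bounded length from $Y$, realized by maps in $\cK$, and extend the covectors backwards. After rescaling, we have arbitrarily long $(\theta,C_0)$-amplifying segments that start in $Y$, with $\theta$ and $C_0$ fixed.

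Fix $k$ with $\theta k>K+1$. For each $r$ apply Proposition~\ref{prop:lower}(a), with $n=n_r\ge r$ so large that the kicks have $C^r$ size at most $1/r$. Each $r$ contributes finitely many paths $t\mapsto g_j\circ h_j^{\alpha,t}$. For $r\ge r_0$ these paths, together with the constant paths in $\cK$, form a compact set of paths in $\cU$.

By hypothesis, the linear functionals $\psi\mapsto\partial_t^kF(\alpha,t_*)$ obtained in this way are pointwise bounded on $C^\infty(M)$. By the Banach--Steinhaus theorem, they are bounded by $C\|\psi\|_{C^{r_1}}$ for some $C$ and $r_1$. This contradicts \eqref{eq:derivative} as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
For $m=\vol$, the trapping region in Lemma~\ref{lem:necessary} is $M$. Combine that lemma with Lemma~\ref{lem:structure} and Proposition~\ref{prop:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
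Let $\mu$ be the SRB measure of a hyperbolic attractor. It is the Ces\`aro limit of $f^i_*m$, for a smooth measure $m$ supported near the attractor. Apply Proposition~\ref{prop:upper} to sequences that begin with $i$ copies of $f$. The bounds are uniform in $i$, so they pass to $\mu$. They also pass to finite convex combinations.

Conversely, let $\mu$ be invariant with smooth response to forcing. Let $U\supset\supp\mu$ be given by Lemma~\ref{lem:necessary}. Let $\Sigma$ be the convex hull of the finitely many SRB measures given by Lemma~\ref{lem:structure}.

Compose the flows of finitely many vector fields that span $TM$. This gives diffeomorphisms $H_s$, $s\in\R^l$, such that $H_0=\mathrm{id}$ and $s\mapsto H_s(x)$ is a submersion near $0$ for every $x$. For small $\epsilon$, the average $\nu_\epsilon$ of $(H_s)_*\mu$ over $|s|<\epsilon$ is absolutely continuous and supported in $U$. So the Ces\`aro averages of $f^n_*\nu_\epsilon$ converge to some $\mu_\epsilon\in\Sigma$.

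Use the hypothesis with $k=1$, perturbing only the first map. Since $\mu$ is invariant,
\[
\Big|\int\psi\circ f^n\,d\nu_\epsilon-\int\psi\,d\mu\Big|\le C_\psi\,\epsilon\qquad\text{for all }n\ge1 .
\]
Hence $\mu_\epsilon\to\mu$. As $\Sigma$ is closed, $\mu\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Let $f$ be expanding. In an adapted metric the inverse branches of all nearby maps are contractions. So, with $\Gamma_0=\deg(f)e^{\sup\phi}$, the operator $\cL_{g,\phi}$ has norm at most $\Gamma_0$ on $C^0$, and
\[
\|\cL_{g,\phi}u\|_{C^j}\le\Gamma_0\|u\|_{C^j}+C_j\|u\|_{C^{j-1}}.
\]
The constant $C_j$ is uniform on compact sets of maps. Compositions of length $n$ thus have norm $O(n^j\Gamma_0^n)$ on $C^j$. By Leibniz's rule, any $\Gamma>\Gamma_0$ works.

Conversely, suppose that $\cU$ and $\Gamma$ exist and that $f$ has a bounded covector orbit. Construct amplifying segments as in Lemma~\ref{lem:necessary}, without the prefix. Choose $k$ with $\theta k>K+1+\log\Gamma$, and use Proposition~\ref{prop:lower}(b). The end of that proof gives a contradiction, now by the Banach--Steinhaus theorem for the bilinear forms $(u,\psi)\mapsto\Gamma^{-n}\partial_t^kF(\alpha,t_*)$.

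So $f$ has no bounded covector orbit. Its natural extension is transitive. By the theorem of Selgrade and Sacker--Sell, the derivative cocycle over it is hyperbolic, with stable bundle of constant dimension. The measure with positive exponents shows that this dimension is zero. Hence $f$ is expanding.
\end{proof}

\section{Some examples}\label{s.examples}

\subsection{Robustly non-hyperbolic diffeomorphisms}

Theorem~\ref{thm:A} applies to the robustly transitive non-Anosov diffeomorphisms of Shub, Ma\~n\'e, Bonatti--D\'\i az and Bonatti--Viana, described in \cite{BDV05}. Every $C^1$-neighborhood of one of them contains a path satisfying \eqref{eq:growth}, however fast the physical measures mix.

Theorem~\ref{thm:B}(2) applies to Newhouse's horseshoes with persistent tangencies \cite{Ne79}. It also applies to robust heterodimensional cycles between infinite basic sets, where one of the two connections is non-transverse for reasons of dimension.

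\subsection{Neutral directions}

For the time-one map of an Anosov flow, a covector that annihilates the strong stable and strong unstable bundles has a bounded orbit. So the volume does not have smooth response to forcing, even when the first order formula of \cite{Do04} holds.

\subsection{Volumes of basins}

Consider a path of structurally stable diffeomorphisms. By Theorem~\ref{thm:D}, the Ces\`aro averages of $R_n$ are bounded in every $C^k$. They converge pointwise, and hence in $C^\infty$. Locally in $t$, take $\psi$ equal to $1$ near one attractor and to $0$ near the others. It follows that the volume of each basin is a $C^\infty$ function of $t$, even when the basin boundary is fractal.

\subsection{Intermittent and derived from expanding maps}

The maps studied in \cite{BCV16} have expanding equilibrium states. They include circle maps with a neutral fixed point and deformations of expanding maps with a saddle. Theorem~\ref{thm:E} applies to every smooth transitive map in that class. Unless the map is uniformly expanding, the exponential growth rates of the parameter derivatives of its time-dependent transfer operators are unbounded as the order increases.

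\end{document}
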